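\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}\,}\newcommand{\Prm}{{\mathbb P}}
\newcommand{\Q}{{\mathcal Q}}\newcommand{\seq}{{\rm seq}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Locally Private Complexity of Linear Queries\\ and the Adaption Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Under local differential privacy, the number of users that a non-interactive protocol needs to answer a family of linear queries is governed by an approximate factorization norm. We show that this characterization fails for interactive protocols, and that each further round can save exponentially many users. For fixed $k$ and fixed accuracy we construct counting queries on a universe of size $N$ which can be answered for all input distributions in $k+1$ rounds with $(\log N)^{O(1)}$ users, while $k$ rounds require $\Omega(N)$ users. Up to logarithms no larger gap is possible. The hierarchy continues up to $k$ of order $\log N$ and holds for agnostic learning as well. We also obtain, for each $k$, one infinite family of queries whose complexity is polynomial in the inverse accuracy with $k+1$ rounds and exponential with $k$ rounds.
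\end{abstract}

\section{Introduction}
\label{sec:1}
Let $Z$ be a finite set, the universe, and let $\Q$ be a finite family of functions $q:Z\to[0,1]$, called a workload of linear queries. We consider the simultaneous computation of the means
\begin{equation}
\label{eq:S}
S^{\Q}P=\big(\langle P,q\rangle\big)_{q\in\Q}\in\ell_\infty(\Q),\qquad \langle P,q\rangle=\sum_{z\in Z}P(z)q(z).
\end{equation}
The input $P$ is an arbitrary probability measure on $Z$. Information comes from $n$ users, each of whom holds an independent sample from $P$ and publishes only $\epsilon$-differentially private messages. Let $n_k(\Q,\alpha,\epsilon)$ be the least number of users for which error $\alpha$ can be reached in $k$ rounds. Protocols with $k=1$ are called non-interactive.

Thus \eqref{eq:S} is a linear problem on a convex set, and one may ask whether adaption helps. For noise-free linear information and randomized algorithms this question of Novak \cite{Nov96} was answered by Heinrich \cite{Hei23,Hei24}; see \cite{KNU24,KNU26} for bounds on the possible gain. Under local privacy, Edmonds, Nikolov, and Ullman \cite{ENU20} determined $n_1$, up to logarithmic factors in the number of users and in the accuracy, in terms of the approximate $\gamma_2$ norm of the workload. Edmonds, Nikolov, and Pitassi \cite{ENP22} did the same for agnostic learning. Both lower bounds are confined to one round. To our knowledge it has remained open whether they survive interaction, even in the following weak form. Is there a constant $c$ such that for all workloads and all $k,\alpha,\epsilon$
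\begin{equation}
\label{eq:problem}
n_1(\Q,c\alpha,\epsilon)\le c\Big(n_k(\Q,\alpha,\epsilon)\,(\alpha\epsilon)^{-1}\log(2|Z||\Q|)\Big)^{c}\;?
\end{equation}

Interaction is known to help for other locally private tasks. Exponential gaps were found for learning masked parities under the uniform distribution \cite{KLNRS11}, for realizable learning of decision lists and halfspaces \cite{DF19,DaF21}, for convex optimization \cite{DaF21}, and, with a hierarchy of rounds, for pointer chasing \cite{JMR20}. Smaller gaps occur for sparse means \cite{ACST22} and quadratic functionals \cite{BRS23}. In each of these cases either the input satisfies a non-convex promise or the quantity sought is not linear in $P$. For a single linear functional on a convex model, on the other hand, interaction does not improve the rate under mild assumptions \cite{RS20}.

We show that the answer to \eqref{eq:problem} is negative, already for $k=2$. More generally, for each fixed $k$ the ratio $n_k/n_{k+1}$ can be of order $|Z|$ up to logarithms, which is the largest possible order, and some workloads need a number of rounds of order $\log|Z|$. These results are Theorem \ref{theo:1} and Corollary \ref{cor:1}. The lower bounds allow every user to speak in every round. The upper bounds use one bit from each user. We count users only, and the workloads are obtained by a probabilistic construction.

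The method comes from \cite{Hei24}. There the mean of a matrix is computed by first estimating the norms of the rows and then sampling mainly in the large rows. Non-adaptive algorithms fail on a randomly chosen row filled with random signs. In our setting a row is a subset of the universe, its norm is its mass, and the query asks for a signed mass. Disjoint rows would give a workload of bounded $\gamma_2$ norm, which is easy in one round. So the rows must overlap heavily. The main task is to arrange that, nevertheless, for \emph{every} input only a few rows matter and that these can be located privately. Nesting such systems of rows produces the hierarchy.

Section \ref{sec:2} describes the model and contains a general lower bound for protocols with few rounds. In Section \ref{sec:3} we introduce the workloads and analyze the adaptive protocol. Section \ref{sec:4} gives the lower bound and the main theorem. In Section \ref{sec:5} we use a direct sum, as in \cite{Hei24}, to get one problem with an exponential gap at all small accuracies.

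\section{Preliminaries}
\label{sec:2}
We write $[N]=\{1,\dots,N\}$ and $\log=\log_2$. The symbols $c,c_1,\dots$ denote positive absolute constants, and $c_k$, in Section \ref{sec:5} only, denotes constants depending on $k$. Their values may change from line to line. Throughout, $0<\epsilon\le1$.

A $k$-round protocol first draws a public random element $\omega$. Users $1,\dots,n$ hold $z_1,\dots,z_n\in Z$. In round $j$, user $i$ publishes a message from a finite alphabet, drawn independently of the other users according to a law $R_{ij}(\,\cdot\,|z_i,\zeta_{<j},\omega)$. Here $\zeta_{<j}$ is the transcript of the earlier rounds. Private memory would add nothing, since a user can resample it given her datum and the transcript. The output is a function of $\omega$ and the whole transcript. We always require $\epsilon$-privacy: for each $\omega$, changing one $z_i$ changes the probability of any transcript by a factor of at most $e^\epsilon$.

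These are the fully interactive protocols of \cite{JMNR19}. A protocol is sequential if each user speaks in one round only. We let $n_k(\Q,\alpha,\epsilon)$ be the least $n\ge1$ for which some $k$-round protocol has the following property. For every $P$ and independent $z_i\sim P$, its output is within $\alpha$ of $S^\Q P$ in $\ell_\infty(\Q)$ with probability at least $2/3$. Restricting to sequential protocols defines $n_k^\seq\ge n_k$.

For a finite family $\mathcal F$ of real functions on $Z$, let $\gamma_2(\mathcal F)$ be the least $\Gamma$ for which there are Euclidean vectors with
\[
f(z)=\langle\phi_f,\psi_z\rangle,\qquad \|\phi_f\|\le\Gamma,\qquad\|\psi_z\|\le1\qquad(f\in\mathcal F,\ z\in Z).
\]
Then $|f|\le\Gamma$. Composing all $f$ with one mapping, or extending them by zero, does not increase $\gamma_2$. A single function bounded by $1$ has $\gamma_2\le1$, and so has the family of all indicators of points. Every workload satisfies $\gamma_2(\Q)\le|Z|^{1/2}$.

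The next lemma is the local factorization mechanism of \cite{ENU20}, which builds on \cite{DJW18}. We include the short proof.

\begin{lemma}
\label{lem:mech}
Let $\Gamma\ge\max(1,\gamma_2(\mathcal F))$, $0<\tau\le1$, and $0<\eta\le 1/3$. There is a one-round protocol with at most $c\,\Gamma^2\tau^{-2}\epsilon^{-2}\ln(|\mathcal F|/\eta)$ users, each sending one bit, which with probability at least $1-\eta$ estimates all $\langle P,f\rangle$, $f\in\mathcal F$, within $\tau$.
\end{lemma}
\begin{proof}
Adding a coordinate, we may assume $\|\psi_z\|=1$. Put $\kappa=\tanh(\epsilon/2)\ge\epsilon/3$. Each user is assigned her own public standard Gaussian vector $g$ and sends $\xi\in\{\pm1\}$ with conditional mean $\kappa\,{\rm sign}\langle g,\psi_z\rangle$. This is $\epsilon$-private. The variable $(\pi/2)^{1/2}\kappa^{-1}\xi\langle\phi_f,g\rangle$ has mean $\langle P,f\rangle$. Its modulus is that of a centered Gaussian with standard deviation at most $c\Gamma/\epsilon$. Averaging over the users, the subgaussian tail bound and a union bound over $f$ give the claim.
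\end{proof}

We recall an inequality of Hoeffding \cite{Hoe63}. If $\Sigma$ is the sum of $m$ values drawn without replacement from a finite population in $[0,1]$ with mean $\mu$, then
\begin{equation}
\label{eq:hoe}
\E e^{\lambda\Sigma}\le(1-\mu+\mu e^\lambda)^m\le e^{\lambda m\mu+\lambda^2m/8}\qquad(\lambda\in\R).
\end{equation}
Integration over a Gaussian $\lambda$ shows that for a real random variable $Y$
\begin{equation}
\label{eq:subg}
\E e^{\lambda Y}\le e^{\lambda^2\sigma^2/2}\ \ (\lambda\in\R)\qquad\text{implies}\qquad \E e^{Y^2/(4\sigma^2)}\le\sqrt2 .
\end{equation}
For $t\in\N$, a function $p:X\to[0,1/t]$ with $\sum_xp(x)\le1$ is called $t$-\emph{flat}. For such $p$, $F\ge0$, and $|X|\ge t$ we have
\begin{equation}
\label{eq:flat}
\langle p,F\rangle\le\frac1t\max_{A\subseteq X,\,|A|=t}\ \sum_{x\in A}F(x).
\end{equation}

Now we prove the general lower bound. It combines round elimination, as known from pointer chasing \cite{NW93}, with the divergence estimates of \cite{DJW18,ENU20}. Given $K_1,\dots,K_k\in\N$, put $V_0=\{\emptyset\}$ and $V_j=[K_1]\times\dots\times[K_j]$. For $v\in V_k$ let $v|j=(v_1,\dots,v_j)$.

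\begin{lemma}
\label{lem:rounds}
Let $P_w$ $(w\in V_1\cup\dots\cup V_k)$ and $P_{v,s}$ $(v\in V_k,\ s=\pm1)$ be probability measures on $Z$. Suppose that
\begin{equation}
\label{eq:spread}
\frac1{K_j}\sum_{v_j=1}^{K_j}\langle P_{v,s}-P_{v|j},f\rangle^2\le\Delta
\end{equation}
for all $j\in[k]$, $s=\pm1$, $f:Z\to[0,1]$, and all values of the coordinates of $v$ other than $v_j$. Consider a $k$-round protocol with $n$ users. If for every $v$ some event concerning its output has probability at least $2/3$ under $P_{v,1}$ and at most $1/3$ under $P_{v,-1}$, then $n\ge(1600\,k\epsilon^2\Delta)^{-1}$.
\end{lemma}
\begin{proof}
Fix $\omega$. By privacy, a partial transcript which has positive probability for one data set has positive probability for all. Fix such a transcript $\zeta_{<j}$ and a user $i$. Let $A(z)$ be the product, over the rounds $l<j$, of the probabilities $R_{il}(\,\cdot\,|z,\zeta_{<l},\omega)$ of her messages in $\zeta_{<j}$. For a possible next message $\xi$ put
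\[
B_\xi(z)=A(z)R_{ij}(\xi|z,\zeta_{<j},\omega).
\]
The probability of a partial transcript is the product of such factors over the users. So privacy gives $\max A\le e^\epsilon\min A$ and $\max B_\xi\le e^\epsilon\min B_\xi$. With $\epsilon'=e^\epsilon-1$ we can therefore write
\[
A=(\min A)(1+\epsilon'f),\qquad B_\xi=(\min B_\xi)(1+\epsilon'f_\xi),\qquad f,f_\xi:Z\to[0,1].
\]
Under an input $P$, the messages of round $j$ are conditionally independent given $\zeta_{<j}$, and that of user $i$ has the law
\[
r_P(\xi)=\langle P,B_\xi\rangle/\langle P,A\rangle .
\]
This is a mixture of the laws $B_\xi(z)/A(z)$, $z\in Z$. Hence $r_P\le e^{2\epsilon}r_0$, where $r_0$ is the law belonging to a fixed $z_0$. For two inputs $P,P'$ we have
\[
|\ln r_P(\xi)-\ln r_{P'}(\xi)|\le\epsilon'\big(|\langle P-P',f_\xi\rangle|+|\langle P-P',f\rangle|\big).
\]
Using $|x-y|\le\max(x,y)|\ln x-\ln y|$, we obtain for the Kullback--Leibler divergence
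\begin{align}
D(r_{P'}\|r_P)&\le\sum_\xi(r_{P'}(\xi)-r_P(\xi))(\ln r_{P'}(\xi)-\ln r_P(\xi))\notag\\
&\le2e^{2\epsilon}\epsilon'^2\sum_\xi r_0(\xi)\big(\langle P-P',f_\xi\rangle^2+\langle P-P',f\rangle^2\big).\label{eq:KL}
\end{align}

Let $T_{v,s}$ be the law of the transcript under $P_{v,s}$. Let $T_v$ be the law of the artificial transcript in which the messages of round $j$ are drawn independently from the laws $r_{P_{v|j}}$. It does not depend on $s$. By the chain rule,
\[
D(T_v\|T_{v,s})=\sum_{j=1}^k\sum_{i=1}^n\mathbb E_{\zeta_{<j}\sim T_v}\,D\big(r_{P_{v|j}}\big\|r_{P_{v,s}}\big).
\]
Under $T_v$ the law of $\zeta_{<j}$ depends only on $v|(j-1)$. Moreover, $r_0,f,f_\xi$ depend only on $i$ and $\zeta_{<j}$. In the term $(j,i)$ we may thus average over $v_j$ first. By \eqref{eq:KL} and \eqref{eq:spread} this average is at most $4e^{2\epsilon}\epsilon'^2\Delta\le88\epsilon^2\Delta$.

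It follows that the mean of $D(T_v\|T_{v,s})$ over $v\in V_k$ is at most $88kn\epsilon^2\Delta$. By Pinsker's inequality and the triangle inequality, the mean total variation distance between $T_{v,1}$ and $T_{v,-1}$ is at most $2(44kn\epsilon^2\Delta)^{1/2}$. This holds for each $\omega$. The assumption says that the average over $\omega$ is at least $1/3$, and the claim follows.
\end{proof}

\section{Algorithms and Upper Bounds for Linear Queries}
\label{sec:3}
We first isolate the property of the rows that the protocol needs. Let $(L_a)_{a\in[K]}$ be a family of subsets of $[M]$. For $0<\beta\le1$, $t\in\N$, and $\Gamma\ge1$ we call it a $(\beta,t,\Gamma)$-\emph{sieve} if there are functions $G_a:[M]\to\R$ such that
\begin{itemize}
\item[(S1)] $G_a\ge1_{L_a}$ for all $a$,
\item[(S2)] $\gamma_2(\{G_a:a\in[K]\})\le\Gamma$,
\item[(S3)] for every $t$-flat $p$, fewer than $t$ indices $a$ satisfy $\langle p,G_a\rangle\ge\beta$.
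\end{itemize}
Condition (S3) remains true when $t$ is increased.

Next we define a \emph{tree} of depth $k$. Let $N=N_0\ge N_1\ge\dots\ge N_k$. For $j\in[k]$ let $(L^j_a)_{a\in[K_j]}$ be a family of $N_j$-element subsets of $[N_{j-1}]$, where
\begin{equation}
\label{eq:K}
N_{j-1}/2\le K_j\le N_{j-1}.
\end{equation}
To each node $w\in V_j$ we attach a row $X_w\subseteq[N]$ with $|X_w|=N_j$, starting from $X_\emptyset=[N]$. If $w\in V_{j-1}$, we choose a bijection $\pi_w:X_w\to[N_{j-1}]$ and define the rows of the children $wa\in V_j$ by
\[
X_{wa}=\pi_w^{-1}(L^j_a)\qquad(a\in[K_j]).
\]
For each leaf $v\in V_k$ we choose signs $\sigma_v:[N]\to\{\pm1\}$ and put $X_v^s=\{x\in X_v:\sigma_v(x)=s\}$. Let $h_{v,s}$ equal $1$ on $X_v^s$ and $-1$ elsewhere. The class $\mathcal H$ of the tree consists of these at most $2N^k$ functions.

The universe is $Z=[N]\times\{\pm1\}$. The workload $\Q$ of the tree consists of the classification errors
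\[
q_h(x,y)=1_{\{h(x)\ne y\}}\qquad(h\in\mathcal H).
\]
For an input $P$ put $p(x)=P(x,1)+P(x,-1)$ and $\nu(x)=P(x,1)-P(x,-1)$. Then $|\nu|\le p$ and
\begin{equation}
\label{eq:loss}
\langle P,q_{h_{v,s}}\rangle=P\{y=1\}-\nu(X_v^s).
\end{equation}
We say that the tree has $(\beta,t)$-\emph{width} at most $J$ if the following holds. For every $t$-flat $p'$ on $[N]$ and every $0\le j<k$, at most $J$ nodes $w\in V_j$ satisfy $p'(X_w)\ge\beta$.

\begin{proposition}
\label{pro:upper}
Let $0<\alpha\le1$, $\beta=\alpha/4$, and $0<\eta\le1/3$. Suppose that the $k$ families of a tree are $(\beta,t,\Gamma)$-sieves and that its $(\beta,t)$-width is at most $J$. Then there is a sequential $(k+1)$-round protocol with at most
\begin{equation}
\label{eq:users}
c\,kJt^2\Gamma^2\alpha^{-2}\epsilon^{-2}\ln(kJtN/\eta)
\end{equation}
users, each sending one bit, which for every $P$ approximates $S^\Q P$ within $\alpha$ with probability at least $1-\eta$.
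\end{proposition}
\begin{proof}
Let $G^j_a$ be the functions belonging to the $j$-th sieve. For $w\in V_{j-1}$ let $F_{wa}=G^j_a\circ\pi_w$ on $X_w$ and $F_{wa}=0$ elsewhere. Then $F_{wa}\ge1_{X_{wa}}$, and for fixed $w$ the family $(F_{wa})_a$ has $\gamma_2\le\Gamma$. Every estimate below is obtained by a call of Lemma \ref{lem:mech}, with fresh users and failure probability $\eta/(6kJt)$.

\emph{Large atoms.} In round 1 we estimate all $P(z)$ within $\tau/2$, where $\tau=\beta/(16t\Gamma)$. This yields $\hat p$ and $\hat\nu$ with pointwise error at most $\tau$. Put
\[
H=\{x:\hat p(x)\ge1/(2t)\},\qquad p'=p\,1_{[N]\setminus H}.
\]

\emph{Large rows.} Let $C_0=\{\emptyset\}$. In round $j\in[k]$ we make two calls for each $w\in C_{j-1}$. They estimate $\langle p,F\rangle$ within $\beta/4$, for $F=1_{X_w}$ and for all $F=F_{wa}$, respectively. After the round we subtract $\sum_{x\in H}\hat p(x)F(x)$ from each estimate and denote the result by $\hat m(F)$. In particular, the calls of round 1 do not require knowledge of $H$. We put
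\[
C_j=\big\{wa:\ w\in C_{j-1},\ \hat m(1_{X_w})\ge3\beta/2,\ \hat m(F_{wa})\ge3\beta/2\big\}.
\]
If $|C_j|>Jt$, the protocol stops with output $0$.

\emph{Signed masses.} In round $k+1$ we estimate $P\{y=1\}$, and $\nu(X_v^s\setminus H)$ for all $v\in C_k$ and $s=\pm1$, each within $\beta/4$. For $v\notin C_k$ we estimate $\nu(X_v^s\setminus H)$ by $0$. Adding $\hat\nu(X_v^s\cap H)$ gives an estimate of $\nu(X_v^s)$, and the output is formed according to \eqref{eq:loss}.

There are at most $2kJt+2Jt+2\le6kJt$ calls, each for at most $2N$ functions. Put $\Lambda_0=\alpha^{-2}\epsilon^{-2}\ln(kJtN/\eta)$. The call for the atoms needs at most $ct^2\Gamma^2\Lambda_0$ users and every other call at most $c\Gamma^2\Lambda_0$. This proves \eqref{eq:users}.

With probability at least $1-\eta$ all calls succeed, which we now assume. Since $\tau\le1/(4t)$, we have $p\ge1/(4t)$ on $H$ and $p\le1/t$ off $H$. So $|H|\le4t$ and $p'$ is $t$-flat. As $|F|\le\Gamma$,
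\begin{equation}
\label{eq:mhat}
|\hat m(F)-\langle p',F\rangle|\le\beta/4+4t\tau\Gamma=\beta/2.
\end{equation}
If $wa\in C_j$, then \eqref{eq:mhat} gives $p'(X_w)\ge\beta$ and $\langle p',F_{wa}\rangle\ge\beta$. The first inequality holds for at most $J$ nodes $w$. For fixed $w$ the second holds for fewer than $t$ indices $a$, by (S3) applied to $p'\circ\pi_w^{-1}$. Hence the protocol does not stop early.

Conversely, let $p'(X_{wa})\ge2\beta$. Then $p'(X_w)\ge2\beta$ and $\langle p',F_{wa}\rangle\ge2\beta$. Induction on the level and \eqref{eq:mhat} show that $wa\in C_j$. Therefore every leaf $v\notin C_k$ satisfies
\[
|\nu(X_v^s\setminus H)|\le p'(X_v)<2\beta .
\]
The error of each output is thus at most $\beta/4+4t\tau+2\beta\le\alpha$.
\end{proof}

The lower bound will be of order $N_k$, so we need sieves with large sets. They are obtained from spherical caps.

\begin{lemma}
\label{lem:gauss}
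Let $0<\alpha\le1$, $r=\lceil100/\alpha\rceil$, $\ell\in\N$, and let $M$ be a power of $2$ with $2^{r+\ell/2}\le M\le2^\ell$. Then there is an $(\alpha/4,\ell^2,\ell^3)$-sieve consisting of $M$ subsets of $[M]$, each of size $2^{-r}M$.
\end{lemma}
\begin{proof}
The assumptions imply $\ell\ge200$. Put $\beta=\alpha/4$, $\Lambda=16/\beta\ge64$, $t_0=2\ell$, and $m=20\ell^3$.

There are unit vectors $u_1,\dots,u_M\in\R^m$ with $|\langle u_a,u_{a'}\rangle|\le1/t_0$ for $a\ne a'$. Indeed, normalized random sign vectors fail with probability at most $M^2e^{-m/(2t_0^2)}<1$. By Gershgorin's theorem, the Gram matrix of any $t_0$ of these vectors has all eigenvalues in $[0,2]$. Let $g_1,\dots,g_M$ be independent standard Gaussian vectors in $\R^m$ and define
\[
G_a(x)=\Lambda^{-1}\langle g_x,u_a\rangle^2 .
\]

First, for all $a$ and $x$,
\[
\Prm\{G_a(x)\ge1\}\ge(2/\pi)^{1/2}e^{-(\sqrt\Lambda+1)^2/2}\ge2e^{-\Lambda}\ge2^{1-r}.
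\]
For fixed $a$ these events are independent. By Chernoff's bound, each of the sets $\{G_a\ge1\}$ has at least $2^{-r}M$ elements, except with total probability $M\exp(-2^{\ell/2}/4)$. We let $L_a$ be a subset of $\{G_a\ge1\}$ of exactly this size. Then (S1) holds.

Second, $\|g_x\|^2\le2m$ for all $x$, except with probability $Me^{-m/8}$. Then the vectors $\psi_x=g_x\otimes g_x/(2m)$ and $\phi_a=2m\Lambda^{-1}u_a\otimes u_a$ give (S2) with $\Gamma=2m/\Lambda\le\ell^3$.

Third, let $A,B\subseteq[M]$ have $t_0$ elements each, and let $\lambda_i$ be the eigenvalues of the Gram matrix of $(u_a)_{a\in B}$. Their sum is $t_0$. For $W=\sum_{x\in A,\,a\in B}\langle g_x,u_a\rangle^2$ we get, using $-\ln(1-y)\le2y$ on $[0,1/2]$,
\[
\E e^{W/8}=\prod_i(1-\lambda_i/4)^{-t_0/2}\le e^{t_0^2/4}.
\]
So $\Prm\{W\ge16t_0^2\}\le e^{-7t_0^2/4}$. There are at most $M^{2t_0}\le e^{t_0^2}$ pairs $(A,B)$. Except with probability $e^{-3t_0^2/4}$ we therefore have
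\[
\sum_{x\in A}\sum_{a\in B}G_a(x)<\beta t_0^2\qquad\text{for all such }A,B.
\]
By \eqref{eq:flat}, $\sum_{a\in B}\langle p,G_a\rangle<\beta t_0$ for every $t_0$-flat $p$ and every $B$ of size $t_0$. This is (S3) for $t_0$, hence also for $\ell^2\ge t_0$.

The three exceptional probabilities sum to less than $1$.
\end{proof}

\section{Lower Bounds and Complexity}
\label{sec:4}
We keep the families $(L^j_a)$ fixed and choose the rest of the tree at random. For $w\in V_j$ with $j<k$, let $\pi_w$ be the increasing bijection $X_w\to[N_j]$ followed by a uniformly random permutation of $[N_j]$. The signs $\sigma_v(x)$ are uniform in $\{\pm1\}$. All permutations and signs are independent. We call the result a \emph{random tree}.

A protocol \emph{learns $\mathcal H$ weakly} if it has the following property. Whenever $\langle P,q_h\rangle=0$ for some $h\in\mathcal H$, it outputs with probability at least $2/3$ a function $\hat h:[N]\to\{\pm1\}$ with $\langle P,q_{\hat h}\rangle<1/2$. We do not require $\hat h\in\mathcal H$.

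\begin{proposition}
\label{pro:lower}
Suppose that $N_k\ge2\ln(8k|V_k|)$. With probability at least $3/4$ the random tree has the following property. Every $k$-round protocol which approximates $S^\Q$ with some error $\alpha'<1/2$, or which learns $\mathcal H$ weakly, has at least $cN_k/(k\epsilon^2)$ users.
\end{proposition}
\begin{proof}
Let $P_w$ be uniform on $X_w\times\{\pm1\}$. Let $P_{v,s}$ be the law of $(x,s\sigma_v(x))$ with $x$ uniform on $X_v$.

On $X_v$ we have $h_{v,s}=s\sigma_v$. So $h_{v,s}$ has error $0$ under $P_{v,s}$, and the errors of any function under $P_{v,1}$ and $P_{v,-1}$ sum to $1$. Both kinds of protocols therefore provide the events required in Lemma \ref{lem:rounds}. In the first case the event is that the estimate for $q_{h_{v,1}}$ is below $1/2$. In the second case it is that $\langle P_{v,1},q_{\hat h}\rangle<1/2$. It remains to prove \eqref{eq:spread} with $\Delta=10/N_k$.

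Fix $j$, $s$, and the coordinates of $v$ other than $v_j$. Condition on the permutations at the nodes of $V_0,\dots,V_{j-1}$. They determine all rows up to level $j$. Fix $f:Z\to[0,1]$ and write
\[
f(x,y)=f_0(x)+yf_1(x),\qquad0\le f_0\le1,\quad|f_1|\le1/2 .
\]
For $v_j=a$ put $Y_a=\langle P_{v,s}-P_{v|j},f\rangle$. Then
\[
Y_a=\bigg(\frac1{N_k}\sum_{x\in X_v}f_0(x)-\frac1{N_j}\sum_{x\in X_{v|j}}f_0(x)\bigg)+\frac s{N_k}\sum_{x\in X_v}\sigma_v(x)f_1(x).
\]
The set $X_v$ is a uniformly random $N_k$-element subset of $X_{v|j}$, and the signs are independent of it. We integrate over the signs first and then apply \eqref{eq:hoe}. This gives
\[
\E e^{\lambda Y_a}\le e^{\lambda^2/(8N_k)}e^{\lambda^2/(8N_k)}\qquad(\lambda\in\R),
\]
so $\E e^{N_kY_a^2/2}\le\sqrt2$ by \eqref{eq:subg}. Different values of $a$ involve the permutations and signs of disjoint subtrees. Hence the $Y_a$ are independent, and
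\[
\Prm\Big\{\frac1{K_j}\sum_aY_a^2>\frac{10}{N_k}\Big\}\le2^{K_j/2}e^{-5K_j}.
\]

The left-hand side of \eqref{eq:spread} is convex in $f$ and depends only on the values of $f$ on $X_{v|(j-1)}\times\{\pm1\}$. So it suffices to consider the $\{0,1\}$-valued functions on this set. By \eqref{eq:K} there are $2^{2N_{j-1}}\le2^{4K_j}$ of them. The probability that one of them violates \eqref{eq:spread} is at most
\[
2^{9K_j/2}e^{-5K_j}\le e^{-K_j}\le e^{-N_k/2}.
\]
Finally, there are at most $2k|V_k|$ choices of $j$, $s$, and the fixed coordinates, and $2k|V_k|e^{-N_k/2}\le1/4$.
\end{proof}

Conditions (S1) and (S3) alone bound the width by $t^k$. To reach a growing number of rounds we need an estimate that is not exponential in $k$.

\begin{lemma}
\label{lem:width}
Let $0<\alpha\le1$, $r=\lceil100/\alpha\rceil$, $2kr\le\ell$, and $N_j=2^{\ell-jr}$. Suppose that the $k$ families are $(\alpha/4,\ell^2,\ell^3)$-sieves. Then with probability at least $3/4$ the random tree has $(\alpha/4,\ell^2)$-width at most $\ell^4$.
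\end{lemma}
\begin{proof}
Put $\beta=\alpha/4$, $t=\ell^2$, and $\delta=2^{-r}\le\beta/4$. Fix $1\le j<k$, a set $A\subseteq[N]$ of size $t$, and a set $B\subseteq V_j$ of $t$ nodes with pairwise distinct parents. Condition on the permutations at the levels $0,\dots,j-2$.

For $wa\in B$, the mapping $\pi_w$ sends $A\cap X_w$ to a sample without replacement from $[N_{j-1}]$. The set $L^j_a$ has density $\delta$ in $[N_{j-1}]$. So \eqref{eq:hoe} gives $\E e^{|A\cap X_{wa}|}\le e^{2\delta t}$. These variables are independent because the parents are distinct. Hence
\begin{equation}
\label{eq:width}
\Prm\Big\{\sum_{w'\in B}|A\cap X_{w'}|\ge\beta t^2\Big\}\le e^{(2\delta-\beta)t^2}\le e^{-\beta t^2/2}.
\end{equation}
From $k\le\alpha\ell/200$ we get $(k+1)\ell\le\beta t/25$. The number of triples $(j,A,B)$ is therefore at most $kN^{(k+1)t}\le ke^{\beta t^2/25}$. So with probability at least $3/4$ none of the events in \eqref{eq:width} occurs.

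Assume this, let $p'$ be $t$-flat, and call a node $w'$ heavy if $p'(X_{w'})\ge\beta$. By \eqref{eq:flat}, there are no $t$ heavy nodes of one level with distinct parents. By (S1) and (S3), each parent has fewer than $t$ heavy children. So each level $j<k$ contains at most $t^2$ heavy nodes.
\end{proof}

\begin{theorem}
\label{theo:1}
There are constants $c_1,c_2,c_3>0$ such that the following holds. Let $k,\ell\in\N$, $0<\alpha\le1$, $r=\lceil100/\alpha\rceil$, $2kr\le\ell$, and $N=2^\ell$. Then there is a class $\mathcal H$ of at most $2N^k$ functions $[N]\to\{\pm1\}$ whose workload $\Q=\{q_h:h\in\mathcal H\}$ satisfies, for all $0<\epsilon\le1$ and $0<\alpha'<1/2$,
\begin{gather}
n^\seq_{k+1}(\Q,\alpha,\epsilon)\le c_1\frac{(\log N)^{17}}{\epsilon^2},\label{eq:main1}\\
c_2\frac{2^{-kr}N}{k\epsilon^2}\le n_k(\Q,\alpha',\epsilon)\le n_1^\seq(\Q,\alpha',\epsilon)\le c_3\frac{kN\log N}{\alpha'^2\epsilon^2}.\label{eq:main2}
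\end{gather}
With the rounds and users of \eqref{eq:main1} the class $\mathcal H$ can be learned agnostically: for every $P$, with probability at least $2/3$, one obtains $\hat h\in\mathcal H$ with
\[
\langle P,q_{\hat h}\rangle\le\min_{h\in\mathcal H}\langle P,q_h\rangle+2\alpha .
\]
The lower bound in \eqref{eq:main2} also holds for every $k$-round protocol that learns $\mathcal H$ weakly.
\end{theorem}
\begin{proof}
Put $N_j=2^{\ell-jr}$ and $K_j=N_{j-1}$. For $j\in[k]$ we have $N_{j-1}\ge2^{r+\ell/2}$, so Lemma \ref{lem:gauss} provides the $k$ sieves. Since $\ell\ge200$ and $k\le\ell$,
\[
N_k\ge2^{\ell/2}\ge2\ln(8kN^k).
\]
Thus with probability at least $1/2$ the random tree satisfies the conclusions of both Proposition \ref{pro:lower} and Lemma \ref{lem:width}. We fix such a tree.

The lower bounds follow from Proposition \ref{pro:lower}. Proposition \ref{pro:upper} with $t=\ell^2$, $\Gamma=\ell^3$, $J=\ell^4$, and $\eta=1/3$ gives at most $ck\alpha^{-2}\ell^{15}\epsilon^{-2}$ users. Since $k\alpha^{-2}\le\ell^2$, this proves \eqref{eq:main1}. Choosing a function with the smallest estimated error gives the agnostic learner. The last inequality of \eqref{eq:main2} is Lemma \ref{lem:mech} with $\Gamma=(2N)^{1/2}$.
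\end{proof}

We have not tried to optimize the constants or the power of the logarithm. To describe the largest gap, fix $k$, $\epsilon$, and $0<\alpha<1/2$, and put
\[
g_k(N)=\sup_\Q\frac{n_k(\Q,\alpha,\epsilon)}{n_{k+1}(\Q,\alpha,\epsilon)}.
\]
The supremum runs over all workloads of at most $2N^k$ queries on a universe of size $2N$. As in \cite{ENU20}, let $\gamma_2(\Q,\tau)$ be the least $\gamma_2$ norm of a family which approximates the queries uniformly within $\tau$.

\begin{corollary}
\label{cor:1}
The following hold for all sufficiently large powers $N$ of $2$.
\begin{itemize}
\item[(i)] With constants $b_1,b_2>0$ depending only on $k,\alpha,\epsilon$,
\[
b_1N(\log N)^{-17}\le g_k(N)\le b_2N\log N .
\]
\item[(ii)] For each fixed $0<\alpha\le1/8$ there is a workload on $2N$ points with
\[
\gamma_2(\Q,1/8)\ge b\,(N/\log N)^{1/2},\qquad n_2^\seq(\Q,\alpha,\epsilon)\le c\epsilon^{-2}(\log N)^{17},
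\]
where $b>0$ depends only on $\alpha$. Moreover, the answer to \eqref{eq:problem} is negative.
\item[(iii)] There is a workload on $2N$ points which a sequential protocol answers within $1/8$ with $c\epsilon^{-2}(\log N)^{17}$ users, while every protocol with at most $(\log N)/1600$ rounds and error below $1/2$ needs $c\epsilon^{-2}N^{1/2}/\log N$ users.
\end{itemize}
\end{corollary}
\begin{proof}
The lower bound in (i) follows from Theorem \ref{theo:1}. The upper bound follows from Lemma \ref{lem:mech}, because $\gamma_2(\Q)\le(2N)^{1/2}$ for every workload in question.

For (ii) take $k=1$. Lemma \ref{lem:mech}, applied to an approximating family, gives
\[
n_1(\Q,1/4,1)\le c\max(1,\gamma_2(\Q,1/8))^2\log N .
\]
Comparison with \eqref{eq:main2} yields the bound on the norm. To refute \eqref{eq:problem} for a given $c$, fix $\alpha$ with $c\alpha<1/2$ and let $N\to\infty$ in \eqref{eq:main1} and \eqref{eq:main2}.

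For (iii) take $\alpha=1/8$, so that $r=800$, and $k=\lfloor(\log N)/1600\rfloor$.
\end{proof}

\section{Passing from finite to infinite universes}
\label{sec:5}
The workload of Theorem \ref{theo:1} was built for one prescribed accuracy. We now fix $k$ and construct a single problem that separates $k$ from $k+1$ rounds at all small accuracies. This requires families that are sieves for all $\beta$ at once.

\subsection{Sieves of lines}
We use lines in an integer grid. Testing incidence modulo small primes is an idea from communication complexity, see \cite{CLV19,CHHS23}. Large atoms and lines are also treated separately in Feldman's example for statistical queries \cite{Fel17}.

Let $D\ge2$ and $M=2D^3$, and identify $[M]$ with $[D]\times[2D^2]$. For $a=(a_1,a_2)\in[D]\times[D^2]$ put
\[
L_a=\{(x_1,a_1x_1+a_2):x_1\in[D]\}.
\]
These are $M/2$ sets of size $D$, and any two of them share at most one point.

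\begin{lemma}
\label{lem:lines}
Let $0<\beta\le1$, $t=\lceil13\beta^{-2}\rceil$, and $\Gamma=\lceil2\beta^{-1}\log M\rceil$. Then $(L_a)$ is a $(\beta,t,\Gamma)$-sieve. Every tree built from such families has $(\beta,t)$-width at most $t$.
\end{lemma}
\begin{proof}
Let $p$ be $t$-flat and $d=\lceil4/\beta\rceil\le5/\beta\le t$. Among sets which pairwise share at most one point, fewer than $d$ have mass at least $\beta/2$. Otherwise the union of $d$ of them would have mass at least
\[
d\beta/2-d^2/(2t)\ge2-25/26>1 .
\]
Two distinct nodes of the same level of the tree have rows sharing at most one point, as one sees at the first coordinate where they differ. This proves the bound on the width.

Let $\mathcal R$ be the set of the first $\Gamma$ primes. They are at most $\Gamma^2$. Define
\[
G_a(x)=\Gamma^{-1}\big|\{\rho\in\mathcal R:\ \rho\text{ divides }x_2-a_1x_1-a_2\}\big| .
\]
A non-zero integer of modulus at most $M$ has at most $\log M$ prime divisors. Hence $1_{L_a}\le G_a\le1_{L_a}+\beta/2$. This gives (S1), and with the first paragraph it gives (S3).

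For (S2) take an orthonormal basis indexed by the triples $(\rho,i_1,i_2)$, where $\rho\in\mathcal R$ and $i_1,i_2$ are residues modulo $\rho$. Let $\psi_x$ be $\Gamma^{-1/2}$ times the sum of the basis vectors with $(i_1,i_2)\equiv x$. Let $\phi_a$ be $\Gamma^{-1/2}$ times the sum of those with $i_2\equiv a_1i_1+a_2$. Then $G_a(x)=\langle\phi_a,\psi_x\rangle$, $\|\psi_x\|=1$, and $\|\phi_a\|^2=\Gamma^{-1}\sum_{\rho\in\mathcal R}\rho\le\Gamma^2$.
\end{proof}

For $i\in\N$ put $N_k=2^i$ and $N_{j-1}=2N_j^3$, and use the lines with $D=N_j$ as the $j$-th family. Then \eqref{eq:K} holds and $\log N_0\le3^k(i+1)$. So the assumption of Proposition \ref{pro:lower} is satisfied for all $i\ge i_0$, where $i_0$ depends only on $k$. For these $i$ we obtain a workload $\Q_i$ on a finite set $Z_i$ with
\begin{equation}
\label{eq:blocklow}
n_k(\Q_i,1/3,\epsilon)\ge c_k2^i\epsilon^{-2}.
\end{equation}
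Now apply Proposition \ref{pro:upper} and Lemma \ref{lem:lines}. For \emph{all} $0<\alpha\le1$ and $0<\eta\le1/3$, the workload $\Q_i$ can be answered within $\alpha$, with probability $1-\eta$, by a sequential $(k+1)$-round protocol with at most
\begin{equation}
\label{eq:blockup}
c_k\epsilon^{-2}\alpha^{-10}i^2\Big(i+\ln\frac1{\alpha\eta}\Big)
\end{equation}
users.

\subsection{Infinite sum problems}
Let $Z$ be the disjoint union of the sets $Z_i$, $i\ge i_0$. Let $\Q$ consist of all functions $q/i$ with $q\in\Q_i$, extended by zero outside $Z_i$. The definitions of $n_k$ and $n_k^\seq$ apply without change to this countable problem.

\begin{theorem}
\label{theo:2}
For each $k\in\N$ there are constants $b_1,b_2>0$ such that this workload satisfies, for all $0<\alpha\le1/(3i_0)$ and $0<\epsilon\le1$,
\[
n^\seq_{k+1}(\Q,\alpha,\epsilon)\le b_1\epsilon^{-2}\alpha^{-10}\ln(1/\alpha),\qquad
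n_k(\Q,\alpha,\epsilon)\ge b_2\epsilon^{-2}2^{1/(3\alpha)}.
\]
\end{theorem}
\begin{proof}
For the lower bound let $i=\lfloor1/(3\alpha)\rfloor\ge i_0$. On inputs supported by $Z_i$, a protocol for $\Q$ with error $\alpha$ answers $\Q_i$ with error $i\alpha\le1/3$. Now apply \eqref{eq:blocklow}.

For the upper bound we answer all queries of the blocks $i>1/\alpha$ by $0$. For $i_0\le i\le1/\alpha$ fix a point $z^{(i)}\in Z_i$. Let $P^{(i)}$ be the image of $P$ under the mapping which is the identity on $Z_i$ and sends all other points to $z^{(i)}$. Each user can apply this mapping to her datum. For $q\in\Q_i$,
\[
\sum_{z\in Z_i}P(z)q(z)=\langle P^{(i)},q\rangle-q(z^{(i)})P(Z\setminus Z_i).
\]
We estimate $S^{\Q_i}P^{(i)}$ by the protocol of \eqref{eq:blockup}, and $P(Z\setminus Z_i)$ by Lemma \ref{lem:mech}. In both cases we use error $i\alpha/2$ and failure probability $\alpha/6$. All these protocols run in parallel on disjoint groups of users. With probability at least $2/3$ they all succeed, and after division by $i$ every answer has error at most $\alpha$. The total number of users is at most
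\[
c_k\epsilon^{-2}\sum_{i\ge1}(i\alpha)^{-10}i^3\ln(1/\alpha)\le b_1\epsilon^{-2}\alpha^{-10}\ln(1/\alpha).\qedhere
\]
\end{proof}

In terms of errors and for fixed $\epsilon$, this problem can be solved by $n$ users in $k+1$ rounds with error $O(n^{-1/11})$. With $k$ rounds the error is at least of order $1/\log n$ for all large $n$.

\begin{thebibliography}{99}
\bibitem{ACST22} J. Acharya, C. L. Canonne, Z. Sun, H. Tyagi, The role of interactivity in structured estimation, COLT 2022.
\bibitem{BRS23} C. Butucea, A. Rohde, L. Steinberger, Interactive versus noninteractive locally differentially private estimation: two elbows for the quadratic functional, Ann. Statist. 51 (2023).
\bibitem{CLV19} A. Chattopadhyay, S. Lovett, M. Vinyals, Equality alone does not simulate randomness, CCC 2019.
\bibitem{CHHS23} T.-M. Cheung, H. Hatami, K. Hosseini, M. Shirley, Separation of the factorization norm and randomized communication complexity, CCC 2023.
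\bibitem{DaF21} Y. Dagan, V. Feldman, Interaction is necessary for distributed learning with privacy or communication constraints, J. Privacy and Confidentiality 11(2) (2021).
\bibitem{DF19} A. Daniely, V. Feldman, Locally private learning without interaction requires separation, NeurIPS 2019.
\bibitem{DJW18} J. C. Duchi, M. I. Jordan, M. J. Wainwright, Minimax optimal procedures for locally private estimation, J. Amer. Statist. Assoc. 113 (2018).
\bibitem{ENP22} A. Edmonds, A. Nikolov, T. Pitassi, Learning versus refutation in noninteractive local differential privacy, arXiv:2210.15439.
\bibitem{ENU20} A. Edmonds, A. Nikolov, J. Ullman, The power of factorization mechanisms in local and central differential privacy, STOC 2020.
\bibitem{Fel17} V. Feldman, A general characterization of the statistical query complexity, COLT 2017.
\bibitem{Hei23} S. Heinrich, Randomized complexity of parametric integration and the role of adaption I. Finite dimensional case, arXiv:2306.13471.
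\bibitem{Hei24} S. Heinrich, Randomized complexity of mean computation and the adaption problem, arXiv:2401.14100.
\bibitem{Hoe63} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. 58 (1963).
\bibitem{JMNR19} M. Joseph, J. Mao, S. Neel, A. Roth, The role of interactivity in local differential privacy, FOCS 2019.
\bibitem{JMR20} M. Joseph, J. Mao, A. Roth, Exponential separations in local differential privacy, SODA 2020.
\bibitem{KLNRS11} S. P. Kasiviswanathan, H. K. Lee, K. Nissim, S. Raskhodnikova, A. Smith, What can we learn privately?, SIAM J. Comput. 40 (2011).
\bibitem{KNU24} D. Krieg, E. Novak, M. Ullrich, On the power of adaption and randomization, arXiv:2406.07108.
\bibitem{KNU26} D. Krieg, E. Novak, M. Ullrich, On the power of adaption and randomization 2: Non-symmetric convex sets, arXiv:2610.33733.
\bibitem{NW93} N. Nisan, A. Wigderson, Rounds in communication complexity revisited, SIAM J. Comput. 22 (1993).
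\bibitem{Nov96} E. Novak, On the power of adaption, J. Complexity 12 (1996).
\bibitem{RS20} A. Rohde, L. Steinberger, Geometrizing rates of convergence under local differential privacy constraints, Ann. Statist. 48 (2020).
\end{thebibliography}
\end{document}
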